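# A Herglotz theorem and a von Neumann inequality for power bounded operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the sequences $\varphi(n)=\langle T^n\xi,\eta\rangle$, with $T$ power bounded on a Hilbert space, up to a factor $(\log n)^\varepsilon$. The condition is that $(1-|z|^2)\,|\sum (n+1)\varphi(n)z^n|$ has a majorant which is superharmonic up to a constant. Dually, we determine the best estimate of $\|P(T)\|$, for each polynomial $P$ of degree $N$, up to $(\log N)^\varepsilon$ and a change of the power bound. With the same loss, the whole sequence $(T,T^2,T^3,\dots)$ satisfies von Neumann's inequality on a polydisc of fixed radius. The dependence of the power bound on $\varepsilon$ in our description is optimal in order.

## §0. Introduction

For contractions on Hilbert space, von Neumann's inequality gives the best estimate of $\|P(T)\|$. Dually, their coefficients $\langle T^n\xi,\eta\rangle$ are the Fourier coefficients of measures. Both statements fail for power bounded operators ([F], [L]), and Peller [Pe1] undertook to find what replaces them. For $c\ge1$ and a polynomial $P$, put
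$$|||P|||_c=\sup\{\|P(T)\| : T\in B(\ell_2),\ \sup_n\|T^n\|\le c\}.$$
The problem is to compute this norm by function theory.

Peller proved that, for $P$ of degree $N$ and up to constants depending on $c$,
$$\|P\|_\infty\le|||P|||_c\lesssim\|P\|_{\mathcal L}\lesssim\|P\|_{B^0_{\infty,1}}\lesssim \log N\,\|P\|_\infty .$$
Here $\mathcal L$ is the quotient of $\ell_1\check\otimes\ell_1$ under $e_i\otimes e_j\mapsto z^{i+j}$. Using shift-bounded multipliers of $H^1$, Pisier [Pi] showed that even $\|P\|_{\mathcal L}$ can be too large by a factor $\sqrt{\log N}$. He also pointed out the lack of good sufficient conditions on the dual side.

Peller's bounds have since been extended to semigroups ([H], [BGT], [AL], [ALZ]; see also the survey [Pe2]). Operator space theory expresses $|||P|||_c$ as an infimum over matrix factorizations of arbitrary size and length [BP]. To our knowledge, no explicit quantity was known to approximate $|||P|||_c$ better than within a fixed power of $\log N$.

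We give two such quantities. For a Borel function $g\ge0$ on the unit disc $D$, let
$$\mathcal Mg(z)=\sup_{|z|<r<1}\int_{\mathbb T} g(r\zeta)\,\Pi(z/r,\zeta)\,dm(\zeta),\qquad \Pi(z,\zeta)=\frac{1-|z|^2}{|\zeta-z|^2}.$$
We call $w\colon D\to[0,\infty]$ a *$\lambda$-weight* if $\mathcal Mw\le\lambda w$. Positive superharmonic functions are $1$-weights. Let $W_\lambda$ be the set of $\lambda$-weights with $w(0)\le1$. With $\widetilde P=2P+zP'$, the first quantity is
$$\|P\|_{W_\lambda}=\sup_{w\in W_\lambda}\int_D|\widetilde P|\,w\,dA .$$

For a polynomial $F$ in finitely many of the variables $x_1,x_2,\dots$, put
$$\widehat F(z)=F(z,z^2,z^3,\dots),\qquad \|F\|_{(c)}=\sup\{|F(x)|:|x_n|\le c\ \ \forall n\}.$$
The second quantity is
$$\|P\|_{Q_c}=\inf\{\|F\|_{(c)}:\widehat F=P\}.$$

Our main result (Theorem 2.1) is that, for an absolute constant $K$ and $c'=Kc^2/\varepsilon$,
$$|||P|||_c\le\|P\|_{W_{c^2}}\le Kc^4(\log N)^\varepsilon\|P\|_{Q_{c'}}\le Kc^4(\log N)^\varepsilon|||P|||_{c'} .$$
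Thus no estimate valid for all power bounded operators can improve on the first inequality by a power of $\log N$, for any sequence of polynomials. The description of coefficients is Corollary 2.2. The von Neumann inequality is Corollary 2.3. It shows that the iterated *injective* tensor products used by Peller do capture his norms at this accuracy, although [Pi] argues for replacing them by Haagerup tensor products.

These are not exact equivalences. For the norms $\|\ \|_{W_\lambda}$ the factor $(\log N)^\varepsilon$ is unavoidable, as we show in §3. For the norms $\|\ \|_{Q_c}$ we have not been able to decide whether it is needed.

The proof groups the variables into about $\log N$ blocks and repeatedly halves the set of blocks. The parts of $F$ living in a single half have norms that add up to at most $\|F\|_{(1)}$. In the remaining part, the variables of the lower half can be frozen at a cost of order $\lambda$, which lowers the degree. Halving is familiar from the Rademacher–Menshov theorem and from triangular truncation [KP]. Estimating $\langle(1-zT)^{-2}\xi,\eta\rangle$ by Cauchy–Schwarz and Plancherel is also standard ([G], [SF], [BGT]). The new point is that the resulting majorant is a $c^2$-weight, and that this property is nearly sufficient.

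## §1. Notation and background

The measures $m$ on $\mathbb T$ and $A$ on $D$ are normalized. We write $\log$ for the logarithm to base $2$. The letter $K$ denotes absolute constants, which may change from line to line.

For $P=\sum a_nz^n$ and $\varphi\colon\mathbb N\to\mathbb C$, put $\langle P,\varphi\rangle=\sum a_n\varphi(n)$. As in [Pi], $B_c(\mathbb N)$ is the space of sequences $\langle T^n\xi,\eta\rangle$ with $\sup_n\|T^n\|\le c$, normed by $\inf\|\xi\|\|\eta\|$, and $UB(\mathbb N)=\bigcup_cB_c(\mathbb N)$.

For $t>0$ let
$$p_t(e^{i\theta})=\sum_{n\in\mathbb Z}e^{-t|n|}e^{in\theta}=\sum_{k\in\mathbb Z}\frac{2t}{t^2+(\theta+2\pi k)^2}.\tag{1.1}$$
Then $p_s*p_t=p_{s+t}$, and
$$(t/s)\,p_t\le p_s\le (s/t)\,p_t\qquad(s\ge t).\tag{1.2}$$
For $\psi\in C^2_c(\mathbb R)$, put $[\psi]=\int(|\psi|+|\psi''|)$. The Fourier transform of $\psi$ is at most $[\psi]/(1+y^2)$ in modulus, so Poisson summation gives
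$$\Big|\sum_n\psi(nt)\zeta^n\Big|\le[\psi]\,p_t(\zeta).\tag{1.3}$$
Take an even $\psi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. This yields even trigonometric polynomials $V_t$ and an absolute constant $K_0\ge1$ with
$$\deg V_t\le 2/t,\qquad |V_t|\le K_0p_t,\qquad V_t*h=h\ \text{ if }\deg h\le1/t.\tag{1.4}$$

For a function $f$ on $D$, write $f_t(\zeta)=f(e^{-t}\zeta)$. In these coordinates $dA=2e^{-2t}\,dt\,dm$. Every $w\in W_\lambda$ satisfies
$$p_s*w_t\le\lambda w_{s+t},\qquad\int w_t\,dm\le\lambda.\tag{1.5}$$
The set $W_\lambda$ is convex and invariant under $z\mapsto\bar z$.

We say that $\varphi$ is *dominated by $w$* if
$$\varphi(n)=(n+2)\int_Dz^nf\,dA\quad\text{for some Borel function } f \text{ with } |f|\le w.\tag{1.6}$$
In that case $\langle P,\varphi\rangle=\int\widetilde Pf\,dA$. Hence $\|P\|_{W_\lambda}$ is the supremum of $|\langle P,\varphi\rangle|$ over all $\varphi$ dominated by an element of $W_\lambda$.

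For a bounded sequence $\varphi$, put
$$G_\varphi(z)=\sum(n+1)\varphi(n)z^n,\qquad g_\varphi(z)=(1-|z|^2)|G_\varphi(z)|.$$
Since $\int(1-|z|^2)|z|^{2n}dA=1/((n+1)(n+2))$, we may take $f(z)=(1-|z|^2)G_\varphi(\bar z)$ in (1.6). Thus
$$g_\varphi\le w\in W_\lambda\ \Longrightarrow\ \varphi\text{ is dominated by }z\mapsto w(\bar z).\tag{1.7}$$

Whether a majorant exists can be tested directly. If $g\le w\in W_\lambda$, then $\mathcal M^jg(0)\le\lambda^j$ for all $j$. Conversely, as in Rubio de Francia's iteration, $\sum_{j\ge0}\lambda^{-j}\mathcal M^jg$ is a $\lambda$-weight majorizing $g$. (Each $\mathcal Mg$ is lower semicontinuous, so the iterates are defined.) So a finite function $g$ is majorized by some $\lambda$-weight finite at $0$ if and only if
$$\sup_{j\ge1}\big(\mathcal M^jg(0)\big)^{1/j}<\infty.\tag{1.8}$$

The following is a case of Cole's theorem on quotients of uniform algebras ([W], see also [D]).

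**Lemma 1.1.** *If $|\langle\widehat F,\varphi\rangle|\le\|F\|_{(c)}$ for all $F$, then $\|\varphi\|_{B_c(\mathbb N)}\le1$. Consequently $\|P\|_{Q_c}\le|||P|||_c$.*

**Proof.** By Hahn–Banach, $\langle\widehat F,\varphi\rangle=\int Fh\,d\sigma$ for a probability $\sigma$ on $(c\mathbb T)^{\mathbb N}$ and some $|h|\le1$. Let $E$ and $J$ be the closures in $L_2(\sigma)$ of the polynomials and of the ideal $\{F:\widehat F=0\}$.

Multiplication by $x_n$ induces an operator $T_n$ on $E/J$ with $\|T_n\|\le c$. Since $x_n-x_1^n$ lies in the ideal, $T_n=T_1^n$. The functional $F\mapsto\int Fh\,d\sigma$ vanishes on $J$, so it is given by a vector $\eta$ in the unit ball of $E/J$. Then $\varphi(n)=\langle T_1^n[1],\eta\rangle$. The last assertion follows by duality. ∎

## §2. Main results

**Theorem 2.1.** *Let $P$ be a polynomial of degree at most $N$, where $N\ge4$.*

*(i) For $c\ge1$,*
$$\|P\|_{Q_c}\le|||P|||_c\le\|P\|_{W_{c^2}}.$$

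*(ii) For $\lambda\ge1$ and $c\ge4$,*
$$\|P\|_{W_\lambda}\le K\lambda^2(\log N)^{K\lambda/c}\,\|P\|_{Q_c}.$$

Put $\ell_\varepsilon(n)=(\log(n+2))^{-\varepsilon}$.

**Corollary 2.2.** *Let $\varphi\colon\mathbb N\to\mathbb C$ be bounded.*

*(i) If $\varphi\in B_c(\mathbb N)$, then $g_\varphi$ is majorized by a $c^2$-weight finite at $0$.*

*(ii) If $g_\varphi$ is majorized by a $\lambda$-weight finite at $0$, and $0<\varepsilon\le1$, then $\ell_\varepsilon\varphi\in B_c(\mathbb N)$ with $c=K\lambda/\varepsilon$.*

*In particular, $\ell_\varepsilon\varphi\in UB(\mathbb N)$ for all $\varepsilon>0$ if and only if $g=g_{\ell_\varepsilon\varphi}$ satisfies (1.8) for all $\varepsilon>0$.*

**Corollary 2.3.** *Let $T$ be a Hilbert space operator with $\sup_n\|T^n\|\le c$. Let $F$ be a polynomial in $x_1,\dots,x_N$, where $N\ge4$.*

*(i) For all $R\ge4$,*
$$\|F(T,T^2,\dots,T^N)\|\le Kc^4(\log N)^{Kc^2/R}\,\|F\|_{(R)}.$$
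*In particular the left side is at most $Kc^4\|F\|_{(R)}$ when $R=4c^2\log\log N$.*

*(ii) If $F$ is homogeneous of degree $d\ge1$, then*
$$\|F(T,T^2,\dots,T^N)\|\le(Kc^2)^{d+1}(\log\log N)^{d-1}\,\|F\|_{(1)}.$$

**Remark.** For $d=2$, Peller's estimate by $\|\ \|_{\mathcal L}$ gives (ii) without the $\log\log N$, through Grothendieck's inequality. For $d\ge3$ and $N$ arbitrary commuting contractions, the best constant grows like a power of $N$ [V]. So (ii) is a multilinear Grothendieck inequality special to Hankel forms.

We begin with the only step that uses the operator $T$.

**Lemma 2.4.** *Suppose $\sup_n\|T^n\|\le c$, and let $\varphi(n)=\langle T^n\xi,\eta\rangle$ with $\|\xi\|,\|\eta\|\le1$. Then $g_\varphi\le w$ for some $w\in W_{c^2}$.*

**Proof.** Let $R(z)=(1-zT)^{-1}$ and $w^\xi(z)=(1-|z|^2)\|R(z)\xi\|^2$. Fix $0<r<1$ and $a\in D$. The function $f(\zeta)=\zeta R(r\zeta)\xi$ is holomorphic near $\overline D$, and
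$$f(\zeta)-f(a)=(\zeta-a)R(r\zeta)y,\qquad y=R(ra)\xi .$$
Since $f(a)$ is the mean of $f$ for the measure $\Pi(a,\cdot)\,dm$, we get
$$\int\|f(\zeta)\|^2\,\Pi(a,\zeta)\,dm=\|f(a)\|^2+(1-|a|^2)\int\|R(r\zeta)y\|^2dm\le\Big(|a|^2+c^2\frac{1-|a|^2}{1-r^2}\Big)\|y\|^2,$$
using Plancherel's identity in the last step. Multiplying by $1-r^2$ gives
$$\int w^\xi(r\zeta)\,\Pi(a,\zeta)\,dm\le c^2(1-r^2|a|^2)\|y\|^2=c^2w^\xi(ra).$$
Thus $w^\xi\in W_{c^2}$. The same holds for $w_*^\eta(z)=(1-|z|^2)\|R(z)^*\eta\|^2$. Finally $G_\varphi(z)=\langle R(z)\xi,R(z)^*\eta\rangle$, so $g_\varphi\le(w^\xi+w_*^\eta)/2$. ∎

In the next four lemmas we fix $w\in W_\lambda$ and a sequence $\varphi$ dominated by $w$. We regularize $w$ by setting
$$u_t=\int_0^\infty p_t*w_\tau\ \frac{t\,d\tau}{(t+\tau)^2}.$$
The measure in $\tau$ is a probability, so $\int u_t\,dm\le\lambda$.

**Lemma 2.5.** *If $0<s\le t$, then $p_t*u_s\le44\lambda\,u_t$.*

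**Proof.** By (1.2), $p_{t+s}\le2p_t$. Hence
$$p_t*u_s\le2\int_0^\infty p_t*w_\tau\ \frac{s\,d\tau}{(s+\tau)^2}.$$
For $\tau\ge t$ we have $s/(s+\tau)^2\le4t/(t+\tau)^2$, so this range contributes at most $8u_t$.

For $\tau<t$ and any $\sigma\in[t,2t]$, (1.2) and (1.5) give
$$p_t*w_\tau\le3\,p_t*p_{\sigma-\tau}*w_\tau\le3\lambda\,p_t*w_\sigma .$$
The interval $[t,2t]$ has mass $1/6$ for $t\,d\sigma/(t+\sigma)^2$. Averaging in $\sigma$ gives $p_t*w_\tau\le18\lambda u_t$. So this range contributes at most $36\lambda u_t$. ∎

Now fix an integer $d\ge1$. For $k\ge-1$ put
$$t_k=\frac1{d\,4^{k+2}},\qquad v_k=u_{t_k}.$$

**Lemma 2.6.** *For each $k\ge0$ there is a function $\gamma_k$ on $\mathbb T$ with $|\gamma_k|\le Kd^4v_k$ and*
$$\varphi(n)=\int\zeta^n\gamma_k\,dm\qquad(4^k\le n\le d\,4^{k+1}).$$

**Proof.** Write $t=t_k$. For these $n$ we have $nt\in[\frac1{16d},\frac14]$. Choose $\chi\in C^2$ equal to $1$ on this interval, supported in $[\frac1{32d},1]$, with $|\chi^{(j)}|\le Kd^j$ for $j\le2$. For $y>0$ put
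$$\psi^y(x)=2\chi(x)(x+2t)e^{-y(x+2t)},\qquad\kappa^y(\zeta)=\sum_n\psi^y(nt)\bar\zeta^{\,n}.$$
Then
$$[\psi^y]\le K(d+y)^2e^{-y/(32d)}\le Kd^4(1+y)^{-2}.$$
With $f$ as in (1.6), define
$$\gamma_k=\frac1t\int_0^\infty\kappa^{\tau/t}*f_\tau\,d\tau .$$
By (1.3), $|\gamma_k|\le Kd^4u_t$. For the stated values of $n$,
$$\int\zeta^n\gamma_k\,dm=2(n+2)\int_0^\infty e^{-(n+2)\tau}\int\zeta^nf_\tau\,dm\,d\tau=\varphi(n).\qquad∎$$

We say that $x_n$ belongs to *block $k$* if $4^k\le n<4^{k+1}$. Let $\Delta_kF$ be the sum of the monomials of $F$ whose highest variable belongs to block $k$. For a trigonometric polynomial $h$, put
$$S(h,F)=\sum_k\int\big|h\,\widehat{\Delta_kF}\big|\,v_k\,dm .$$
We abbreviate $\|F\|_{(1)}$ to $\|F\|$. Let $\Lambda=176K_0^2\lambda$. For $e\ge1$ and $q\ge0$, define numbers $C_e(q)$ by
$$C_e(0)=\Lambda,\qquad C_e(q+1)=C_e(q)+\Lambda\sum_{0<i<e}C_i(q).\tag{2.1}$$
The next lemma is the main step.

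**Lemma 2.7.** *Let $I$ be a set of $2^q$ consecutive nonnegative integers. Let $F$ be homogeneous of degree $e$, $1\le e\le d$, in the variables of the blocks $k\in I$. If $-1\le j<\min I$ and $\deg h\le1/t_j$, then*
$$S(h,F)\le C_e(q)\,\|F\|\int|h|\,v_j\,dm .$$

**Proof.** We use induction on $q$. By (1.4),
$$|h|\le K_0\,p_{t_j}*|h|.\tag{2.2}$$
If $I=\{k\}$, then $|\widehat F|\le\|F\|$ on $\mathbb T$. By (2.2) and Lemma 2.5,
$$\int|h|v_k\,dm\le44K_0\lambda\int|h|v_j\,dm .$$
This settles $q=0$.

Now let $|I|=2^{q+1}$. Split $I$ into its lower half $I'$ and its upper half $I''$, with corresponding variables $x'$ and $x''$. Write $F=F_0+\dots+F_e$, where $F_i$ is homogeneous of degree $i$ in $x''$. By Cauchy's formula, $\|F_i\|\le\|F\|$. Also $S(h,F)\le\sum_iS(h,F_i)$.

*The terms $i=0$ and $i=e$.* The average of $F(x',\theta x'')$ over the $e$-th roots of unity $\theta$ is $F_0(x')+F_e(x'')$. These two polynomials are homogeneous of positive degree in disjoint sets of variables, so their arguments can be adjusted independently. Therefore
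$$\|F_0\|+\|F_e\|=\|F_0+F_e\|\le\|F\|.$$
The induction hypothesis, applied on $I'$ and on $I''$, gives
$$S(h,F_0)+S(h,F_e)\le C_e(q)\,\|F\|\int|h|v_j\,dm.\tag{2.3}$$

*The terms $0<i<e$.* Let $s=\max I'$. For $\omega\in\mathbb T$, let $F_i^\omega$ be obtained from $F_i$ by substituting $\omega^n$ for each variable $x_n$ of $x'$. It is homogeneous of degree $i$ in $x''$, and $\|F_i^\omega\|\le\|F\|$.

Every monomial of $F_i$ has its highest variable in $x''$. Hence
$$\widehat{\Delta_kF_i}(\zeta)=\widehat{\Delta_kF_i^\zeta}(\zeta).$$
For fixed $\zeta$, the function $\omega\mapsto h(\omega)\widehat{\Delta_kF_i^\omega}(\zeta)$ is a trigonometric polynomial. Since $j\le s-1$, its degree is at most
$$1/t_j+d\,4^{s+1}\le1/(2t_s).$$
It is therefore reproduced by $V=V_{2t_s}$:
$$h(\zeta)\,\widehat{\Delta_kF_i}(\zeta)=\int h(\omega)\,V(\zeta\bar\omega)\,\widehat{\Delta_kF_i^\omega}(\zeta)\,dm(\omega).$$
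As $\deg V\le1/t_s$, we may apply the induction hypothesis on $I''$, with $s$ in place of $j$ and $V(\cdot\,\bar\omega)$ in place of $h$. This gives
$$S(h,F_i)\le\int|h(\omega)|\,S\big(V(\cdot\,\bar\omega),F_i^\omega\big)\,dm(\omega)\le C_i(q)\,\|F\|\int|h|\,(|V|*v_s)\,dm .$$
By (1.2) and (1.4), $|V|\le2K_0p_{t_s}$ and $p_{t_j}*p_{t_s}\le2p_{t_j}$. So (2.2) and Lemma 2.5 yield
$$\int|h|\,(|V|*v_s)\,dm\le4K_0^2\int|h|\,(p_{t_j}*v_s)\,dm\le\Lambda\int|h|v_j\,dm .$$
Adding these estimates to (2.3) gives the recursion (2.1). ∎

Put $\theta_N(n)=(1-n/N)_+$.

**Lemma 2.8.** *Let $c\ge4$.*

*(i) If $N\ge4$ and $F$ is a polynomial in $x_1,\dots,x_N$, then*
$$|\langle\widehat F,\varphi\rangle|\le K\lambda^2(\log N)^{K\lambda/c}\|F\|_{(c)}.$$

*(ii) If moreover $F$ is homogeneous of degree $d\ge1$, then*
$$|\langle\widehat F,\varphi\rangle|\le(K\lambda)^{d+1}(\log\log N)^{d-1}\|F\|.$$

*(iii) For every $N\ge1$ and every polynomial $F$,*
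$$|\langle\widehat F,\theta_N\varphi\rangle|\le K\lambda^2(\log(N+3))^{K\lambda/c}\|F\|_{(c)}.$$

**Proof.** Let $N\ge4$, and let $q$ be the least integer with $N<4^{2^q}$. Then $2^q\le\log N$.

Suppose first that $F$ is homogeneous of degree $d$. The spectrum of $\widehat{\Delta_kF}$ lies in $[4^k,d\,4^{k+1}]$. We apply Lemma 2.6, and then Lemma 2.7 with $I=\{0,\dots,2^q-1\}$, $j=-1$ and $h=1$:
$$|\langle\widehat F,\varphi\rangle|\le Kd^4S(1,F)\le Kd^4\lambda\,C_d(q)\,\|F\|.\tag{2.4}$$
By induction on $q$, (2.1) gives $C_d(q)\le\Lambda(1+\Lambda q)^{d-1}$. This proves (ii).

The recursion (2.1) does not involve $d$. It also gives, for $R>1$,
$$\sum_{d\ge1}C_d(q)R^{-d}=\frac\Lambda{R-1}\Big(1+\frac\Lambda{R-1}\Big)^q.\tag{2.5}$$
For a general $F$, the homogeneous part of degree $d$ has norm at most $c^{-d}\|F\|_{(c)}$. Also $|\varphi(0)|\le2\lambda$ and $d^4\le K2^d$. Summing (2.4) and using (2.5) with $R=c/2$, we find
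$$|\langle\widehat F,\varphi\rangle|\le K\lambda\Lambda\,(1+4\Lambda/c)^q\,\|F\|_{(c)}.$$
Since $(1+4\Lambda/c)^q\le(\log N)^{6\Lambda/c}$, this proves (i).

For (iii), set $x_n=0$ for $n>N$. This does not change $\langle\widehat F,\theta_N\varphi\rangle$ and does not increase $\|F\|_{(c)}$. Let $F_\omega(x)=F(\omega x_1,\omega^2x_2,\dots)$ for $\omega\in\mathbb T$. Then $\|F_\omega\|_{(c)}=\|F\|_{(c)}$, and $\langle\widehat F,\theta_N\varphi\rangle$ is the average of $\langle\widehat{F_\omega},\varphi\rangle$ against a Fejér kernel. Now apply (i) with $N+3$ in place of $N$. ∎

**Proof of Theorem 2.1.** Part (i) follows from Lemma 1.1, Lemma 2.4 and (1.7).

For (ii), note that $2\theta_{2N}-\theta_N=1$ on $[0,N]$. If $\widehat F=P$, then
$$\langle P,\varphi\rangle=\langle\widehat F,(2\theta_{2N}-\theta_N)\varphi\rangle .$$
Apply Lemma 2.8(iii), using $\log(2N+3)\le(\log N)^2$. Then take the infimum over $F$ and the supremum over $\varphi$. ∎

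**Proof of Corollary 2.2.** Part (i) is Lemma 2.4.

For (ii), we may assume by (1.7) that $\varphi$ is dominated by an element of $W_\lambda$. Choose $c=K\lambda/\varepsilon\ge4$ so that the exponent in Lemma 2.8(iii) is at most $\varepsilon/2$.

The sequence $\ell_\varepsilon$ is convex and decreases to $0$. Hence $\ell_\varepsilon=\sum_{N\ge1}a_N\theta_N$ with $a_N\ge0$. Since $\theta_N(n)\ge1/2$ for $N\ge2n$, we have $\sum_{N\ge2n}a_N\le2\ell_\varepsilon(n)$. This tail bound implies
$$\sum_Na_N(\log(N+3))^{\varepsilon/2}<\infty .$$
So $|\langle\widehat F,\ell_\varepsilon\varphi\rangle|\le C\|F\|_{(c)}$ for some finite $C$ and all $F$, and Lemma 1.1 applies.

The last assertion follows from (1.8) and the identity $\ell_\varepsilon^2=\ell_{2\varepsilon}$. ∎

**Proof of Corollary 2.3.** For unit vectors $\xi,\eta$ and $\varphi(n)=\langle T^n\xi,\eta\rangle$, we have
$$\langle F(T,\dots,T^N)\xi,\eta\rangle=\langle\widehat F,\varphi\rangle .$$
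By Lemma 2.4 and (1.7), Lemma 2.8 applies with $\lambda=c^2$. ∎

## §3. Sharpness

We first show that, for fixed $\lambda$, the exponent in Theorem 2.1(ii) has the right order in $c$. This remains true with $\|P\|_{Q_c}$ replaced by the larger norm $|||P|||_c$. The phenomenon is akin to the estimates of Gurariĭ–Gurariĭ and James for bases of Hilbert space ([GG], [J]), and the construction iterates the Hilbert matrix example of [KP].

**Theorem 3.1.** *For each $c\ge1$ there are arbitrarily large $N$ and polynomials $P$ of degree at most $N$ with*
$$|||P|||_c\le1,\qquad\|P\|_{W_1}\ge(\log N)^{1/(25c)}.$$

**Proof.** *A lower bound for $\|P\|_{W_1}$.* For $0\le r<1$, apply the mean value inequality to $|\widetilde P|$ on the disc $|z-r|<(1-r)/2$. On this disc
$$\Pi(z,1)\ge\frac2{9(1-r)},\qquad \tfrac23|1-z|\le1-r\le2|1-z| .$$
Since $(r^2P(r))'=r\widetilde P(r)$, integration in $r$ gives
$$\operatorname{Var}_{[0,1]}\big(r^2P(r)\big)\le20\int_D|\widetilde P(z)|\,\Pi(z,1)\,dA\le20\,\|P\|_{W_1}.\tag{3.1}$$

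*An auxiliary polynomial.* Let $H_j=1+\dots+1/j$, with $H_0=0$. Put $l=\lceil e^{2\pi c+1}\rceil$. Then $l\le e^{8c}$ and
$$\frac1l\sum_{j=0}^{l-1}H_j=H_l-1\ge2\pi c .$$
Let $L=l^p$ with $p$ large. To each $l$-adic interval $I\subset\{0,\dots,L-1\}$ we attach a polynomial $X_I$ in variables $y_0,\dots,y_L$. For singletons put
$$X_{\{k\}}=\frac{(-1)^k}{2c}(y_k-y_{k+1}).$$
If $I$ has children $I_0<\dots<I_{l-1}$, put
$$X_I=\frac1{\pi cl}\sum_{i\ne j}\frac{y_{\min I_i}\,X_{I_j}}{j-i}.$$
Let $X$ be the polynomial attached to the whole interval. It has degree $p+1$, and the moduli of its coefficients sum to at most $L$.

The matrix $(1/(j-i))_{i\ne j}$ has norm at most $\pi$. By induction, $\|X\|\le1$ whenever the $y_k$ are replaced by commuting Hilbert space operators of norm at most $c$.

Let $y^k$ be the point with coordinates $y_i=1$ for $i\le k$ and $y_i=0$ for $i>k$. Then $X_I(y^k)=0$ for $k\notin I$, while
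$$X_I(y^k)=\frac{H_j}{\pi cl}\,X_{I_j}(y^k)\qquad(k\in I_j).$$
Hence $(-1)^kX(y^k)\ge0$, and
$$\sum_{k=0}^{L-2}|X(y^{k+1})-X(y^k)|\ge\sum_{k=0}^{L-1}|X(y^k)|\ge\frac{2^p}{2c}.$$

*The substitution.* Put $b=L^3$, and let $P$ be obtained from $X$ by setting $y_i=z^{b^{2i+2}}$. Then $|||P|||_c\le1$. The degree of $P$ is at most $N=(p+1)b^{2L+2}$, and $\log N\le L^2$.

At $z=\rho_k=\exp(-b^{-2k-3})$, each $y_i$ is within $1/b$ of the corresponding coordinate of $y^k$. Also $1-\rho_k^2\le1/b$. Therefore
$$|\rho_k^2P(\rho_k)-X(y^k)|\le(p+2)L/b .$$
The points $\rho_k$ increase with $k$, so the variation in (3.1) is at least $2^p/(2c)-1$. Finally
$$2^p\ge L^{\ln2/(8c)}\ge(\log N)^{\ln2/(16c)},$$
and $\ln2/16>1/25$. ∎

Next we show that harmonic weights cannot replace $\lambda$-weights. The proof also illustrates how Theorem 2.1 gives lower bounds without constructing an operator.

**Proposition 3.2.** *For each $\varepsilon>0$ there is $c$ such that, for arbitrarily large $N$, some nonzero polynomial $P$ of degree at most $N$ satisfies*
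$$|||P|||_c\ge(\log N)^{1-\varepsilon}\,\sup_{\omega\in\mathbb T}\int_D|\widetilde P(z)|\,\Pi(z,\omega)\,dA .$$

**Proof.** Let $L$ be a large integer, and put $\tau_k=L^{-k}$ and $\zeta_k=e^{i\tau_k}$. Define $w$ by $w(0)=1$ and
$$w_t(\zeta)=p_t(\zeta)+\sum_{k=1}^L1_{(\tau_{k+1},\tau_k]}(t)\,p_t(\bar\zeta_k\zeta).$$
By (1.1), $p_t(\bar\zeta_k\zeta)\le3p_t(\zeta)$ for $t\ge\tau_k$. Hence $p_s*w_t\le4w_{s+t}$. Also $\int w_t\,dm\le2$, so $w\in W_4$.

Fix a nonzero $\psi\ge0$ of class $C^2$ supported in $[1,2]$. Define $P$ by
$$\widetilde P=\sum_{k=1}^L\beta_k,\qquad\beta_k(z)=\sum_n\psi(n\tau_{k+1})(\bar\zeta_kz)^n .$$
Its degree is at most $N=2L^{L+1}$.

By (1.3), with $y=t/\tau_{k+1}$,
$$|\beta_k(e^{-t}\zeta)|\le K(1+y)^2e^{-y}p_{\tau_{k+1}}(\bar\zeta_k\zeta).$$
Together with (1.2), this gives
$$\int_D|\beta_k|\,\Pi(\cdot,\omega)\,dA\le K\tau_{k+1}\,p_{\tau_{k+1}}(\bar\zeta_k\omega)\le\frac{K\tau_{k+1}^2}{\tau_{k+1}^2+|\omega-\zeta_k|^2}.$$
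For each $\omega$ we have $|\omega-\zeta_k|\ge\tau_k/K$ for all $k$ but at most one. So the supremum in the statement is at most $K(1+L\cdot L^{-2})\le 2K$.

Now let $\tau_{k+1}<t<2\tau_{k+1}$. At the point $e^{-2t}\zeta_k$, we have $\beta_k\ge1/(K\tau_{k+1})$, while the other terms add up to at most $K/(L\tau_{k+1})$ in modulus. Hence, for large $L$,
$$\int|\widetilde P(e^{-t}\zeta)|\,w_t(\zeta)\,dm\ge|\widetilde P(e^{-2t}\zeta_k)|\ge\frac1{K\tau_{k+1}}.$$
Integrating in $t$ and summing over $k$ gives $\|P\|_{W_4}\ge L/K$. By Theorem 2.1,
$$|||P|||_c\ge K^{-1}L(\log N)^{-K/c}.$$
Since $\log N\le(L+2)\log L$, it remains to take $c$ large. ∎

**Final remarks.**

(i) Corollary 2.2(ii) fails for $\varepsilon=0$. If $G_\varphi(z)=(1-z)^{-2-i}$, then $g_\varphi\le e^{\pi/2}\Pi(\cdot,1)$, and $\varphi(n)\sim n^i/\Gamma(2+i)$. Choose $n_j,m_k\to\infty$ with $n_j^i\to1$ and $m_k^i\to-1$. The two iterated limits of $\varphi(n_j+m_k)$ then differ. By weak compactness this cannot happen for $\langle T^{n_j}\xi,T^{*m_k}\eta\rangle$ with $T$ power bounded.

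(ii) Theorems 2.1 and 3.1 together show that $|||\ |||_\theta$ and $|||\ |||_c$ are not equivalent when $c\ge K\theta$. By the equivalence of (i) and (i)′ in [Pi, Theorem 1.1], no two of Peller's norms are equivalent. This answers the question recalled in the introduction of [Pi]. The completely bounded analogue follows from the work of Kalton and Le Merdy [KLM].

(iii) We leave open whether the factor $(\log N)^{Kc^2/R}$ can be removed from Corollary 2.3(i) for some radius $R=R(c)$. By Theorem 3.1, this would need more information about $T$ than Lemma 2.4 provides.
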